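# The optimal constant in the free Berry–Esseen inequality is one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_1,\dots,X_n$ be free, centered, self-adjoint random variables whose variances sum to one. We prove that the Kolmogorov distance between the law of their sum and the semicircle law is at most $\sum_j E\min(X_j^2,|X_j|^3)$. In particular, the free Berry–Esseen inequality holds with constant $1$. This constant is optimal, even for identically distributed summands. We also determine the exact order of the distance, up to the sum of the squared variances. As a consequence we obtain the free Klartag–Sodin theorem, with rate $1/n$ in the Kolmogorov distance.

## 1. Introduction

Let $\gamma_\tau$ be the centered semicircle law of variance $\tau\ge0$. Put $\gamma=\gamma_1$, let $\Phi$ be its distribution function, and write
$$\Delta(\nu)=\sup_x|\nu((-\infty,x])-\Phi(x)|.$$
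Let $\mu_1,\dots,\mu_n$ be centered laws with variances $\sigma_j^2$ satisfying $\sum_j\sigma_j^2=1$, and put $\mu=\mu_1\boxplus\dots\boxplus\mu_n$. We write $X_j$ for a real random variable with law $\mu_j$, and $L_r=\sum_jE|X_j|^r$.

### Previous results

Kargin [9] treated identically distributed summands $X_j=\xi_j/\sqrt n$ with $|\xi_j|\le A$. He proved $\Delta(\mu)\le2^{16}A^3/\sqrt n$ for large $n$.

Chistyakov and Götze [3, 5] proved $\Delta(\mu)\le CL_3$ for identically distributed summands, and $\Delta(\mu)\le CL_3^{1/2}$ in general. They also obtained asymptotic expansions in the identically distributed case. Neufeld [12] proved $\Delta(\mu)\le C\sum_j\|X_j\|_\infty^3$.

The best general result is due to Maejima and Sakuma [11] (August 2026):
$$\Delta(\mu)\le CL_{2+\delta}\qquad(0<\delta\le1),$$
together with a version for truncated moments. They do not optimize the absolute constant $C$, and their proof gives a value above $10^{10}$.

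For classical sums with random weights, Klartag and Sodin [10] obtained the faster rate $1/n$. In the free case, Neufeld [12] obtained the rate $n^{-1/2}$ for $\Delta$. Assuming six moments, she obtained $n^{-3/4}\sqrt{\log n}$ when the third moment vanishes, and $1/n$ in a weaker pseudometric that ignores neighborhoods of the edges $\pm2$.

### New results

Put $\kappa(t)=\min(|t|^2,|t|^3)$ and $L=\sum_jE\kappa(X_j)$.

**Theorem 1.** *For all $n$ and all $\mu_1,\dots,\mu_n$ as above,*
$$\Delta(\mu)\le L .$$
*In particular, $\Delta(\mu)\le L_{2+\delta}$ for every $\delta\in(0,1]$. For each such $\delta$ the constant $1$ is optimal. It remains optimal if the summands are required to be identically distributed and $L_{2+\delta}$ is required to be below any given positive number.*

In Kargin's setting this gives $\Delta(\mu)\le E|\xi_1|^3/\sqrt n\le A/\sqrt n$ for every $n$. The classical Berry–Esseen constant is at most $0.56$ [13], so the free constant is strictly larger. The near-extremal examples have rare jumps of size slightly above $1$, which create spectrum outside $[-2,2]$.

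The second theorem improves the order of the bound. Put
$$M=\sum_jE[X_j^3;\,|X_j|\le1],\qquad Q=\sum_jE\min(X_j^2,X_j^4).$$
Both $|M|$ and $Q$ are at most $L$, and they can be much smaller.

**Theorem 2.** *There are absolute constants $c,C>0$ such that*
$$c\,(|M|+Q)-\sum_j\sigma_j^4\ \le\ \Delta(\mu)\ \le\ \frac{|M|}{3\pi}+CQ .$$
*In particular, $\Delta(\mu)\le\frac1{3\pi}\big|\sum_jEX_j^3\big|+(C+1)L_4$ when $L_4<\infty$. The coefficient $1/(3\pi)$ is optimal.*

For classical two-sided estimates of this kind, see Hall and Barbour [7].

**Corollary 3.** *Let $\xi_1,\dots,\xi_n$ be free and centered, with variance one and fourth moments at most $m_4$. Let $\mu_\theta$ be the law of $\sum_j\theta_j\xi_j$. If $\theta$ is uniform on the unit sphere of $\mathbb R^n$, then $E_\theta\Delta(\mu_\theta)\le Cm_4/n$ with an absolute constant $C$.*

### Method

We use no smoothing inequality. The imaginary part of the logarithmic potential is the harmonic extension of the tail function, and subordination gives its exact derivative when a summand is thinned or shrunk. If Theorem 1 failed, the excess over the claimed bound would have a positive maximum over these deformations. We show that the first-order conditions at this maximum contradict the subordination equations.

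Formula (8) below is a form of the known variational formula for the logarithmic potential of a free convolution; see [6]. Differentiation of subordination identities along segments of measures is also used in [8], for multiplicative convolution.

## 2. Preliminaries

### Configurations

A *configuration* is a list of centered, finitely supported laws $\mu_1,\dots,\mu_n$ with $\sum_j\sigma_j^2\le1$. Its law is
$$\mu=\gamma_\tau\boxplus\mu_1\boxplus\dots\boxplus\mu_n,\qquad \tau=1-\sum_j\sigma_j^2 .$$
The quantities $L,M,Q$ are defined as before, with no contribution from $\gamma_\tau$.

It suffices to prove the inequalities of Theorems 1 and 2 for configurations. To see this, replace each $X_j$ by its conditional expectations on finite $\sigma$-algebras that increase to $\sigma(X_j)$ and contain the events $\{X_j>1\}$ and $\{X_j<-1\}$. Then $L,M,Q$ and the variances converge, and $\tau\to0$. Free convolution is weakly continuous [2]. So is $\Delta$, because $\Phi$ is Lipschitz.

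### Identities for one summand

Let $X$ be centered and finitely supported, with variance $\sigma^2$, and let $\omega\in\mathbb C^+$. Put $r=(\omega-X)^{-1}$ and
$$g=Er,\quad K=E|r|^2,\quad p=1-\frac{|g|^2}{K},\quad m=\frac{E[X|r|^2]}K,\quad \zeta=E[Xr]=\omega g-1. \tag{1}$$
Here $m$ is real and $0\le p<1$, with $p>0$ if $\sigma>0$.

Since $g=E[(\bar\omega-X)|r|^2]=K(\bar\omega-m)$, we have
$$\omega-m=\frac{1-p}{g},\qquad \zeta=mg-p,\qquad p=E\frac{(X-m)^2}{|\omega-X|^2}. \tag{2}$$
The last identity follows by expanding $1=E\big[|(\omega-m)-(X-m)|^2|r|^2\big]$, in which the cross term vanishes.

The Cauchy–Schwarz inequality applied to $\zeta=E[X(r-g)]$, and Jensen's inequality, give
$$|\zeta|^2\le\sigma^2(K-|g|^2)=\sigma^2Kp,\qquad K\ge\frac1{|\omega|^2+\sigma^2}. \tag{3}$$

### Subordination

Write $G_\nu(z)=\int(z-t)^{-1}\nu(dt)$. Given a configuration, put $g=G_\mu(z)$ for $z\in\mathbb C^+$. The subordination theorem [1, 4] provides analytic maps $\omega_j:\mathbb C^+\to\mathbb C^+$ with $\operatorname{Im}\omega_j(z)\ge\operatorname{Im}z$ and
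$$G_{\mu_j}(\omega_j)=g,\qquad z=\frac1g+\tau g+\sum_{j=1}^n\Big(\omega_j-\frac1g\Big). \tag{4}$$
We have used that the subordination function of the factor $\gamma_\tau$ is $1/g+\tau g$.

Let $K_j,p_j,m_j,\zeta_j$ be the quantities (1) for $(X_j,\omega_j)$. By (2), the imaginary part of (4) reads
$$\operatorname{Im}z=\Big(1-\tau|g|^2-\sum_jp_j\Big)\operatorname{Im}\frac1g .$$
Hence
$$\tau|g|^2+\sum_jp_j<1. \tag{5}$$
Multiplying (4) by $g$ gives
$$\sum_j(\sigma_j^2g^2-\zeta_j)=g^2-zg+1. \tag{6}$$
Recall that $g_0=G_\gamma(z)$ satisfies $g_0^2-zg_0+1=0$ and $|g_0|<1$.

### The logarithmic potential

All logarithms are principal. For compactly supported $\nu$ and $z\in\mathbb C^+$, put
$$U_\nu(z)=\int\log(z-t)\,\nu(dt),\qquad T_\nu=\frac1\pi\operatorname{Im}U_\nu .$$
The function $T_\nu$ is the Poisson integral of $x\mapsto\nu((x,\infty))$. Therefore
$$\Delta(\nu)=\sup_{\mathbb C^+}|T_\nu-T_\gamma|. \tag{7}$$

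Fix a configuration. For $(s,\lambda)\in[0,1]^n\times[0,1]^n$, consider the deformed configuration
$$\nu_j=(1-s_j)\delta_0+s_j\operatorname{Law}(\lambda_jX_j),\qquad \tau=1-\sum_js_j\lambda_j^2\sigma_j^2 .$$
Denote its law by $\nu=\nu^{s,\lambda}$.

**Lemma 4.** *For each $z\in\mathbb C^+$, the function $U_\nu(z)$ is continuously differentiable in $(s,\lambda)$, one-sidedly on the boundary. If $g$ and $\omega_j$ belong to the deformed configuration, then*
$$\partial_{s_j}U_\nu=E\log\Big(1-\frac{\lambda_jX_j}{\omega_j}\Big)+\frac{\lambda_j^2\sigma_j^2g^2}2,\qquad
\partial_{\lambda_j}U_\nu=-s_jE\frac{X_j}{\omega_j-\lambda_jX_j}+s_j\lambda_j\sigma_j^2g^2 .$$

*Proof.* The supports of all the measures are uniformly bounded. For large $\operatorname{Im}z$, the functions $g$ and $\omega_j$ are obtained by inverting Cauchy transforms near infinity. By the implicit function theorem they are then smooth in $(s,\lambda)$. Moreover,
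$$U_\nu(z)=\sum_jU_{\nu_j}(\omega_j)+(n-1)\log g+\frac{\tau g^2}2. \tag{8}$$
Indeed, by (4) both sides have $z$-derivative $g$, and both equal $\log z+o(1)$ as $z\to i\infty$.

Let a dot denote a derivative in a parameter. Differentiating (4) at fixed $z$ and multiplying by $g$ gives
$$g\sum_j\dot\omega_j+(n-1)\frac{\dot g}g+\tau g\dot g=-\dot\tau g^2 .$$
Thus (8) yields $\dot U_\nu=\sum_j\dot U_{\nu_j}(\omega_j)-\dot\tau g^2/2$, where $\dot U_{\nu_j}$ is taken at a fixed argument. These are the stated formulas for large $\operatorname{Im}z$.

The functions $g$ and $\omega_j$ take values in half-planes. By Vitali's theorem they are therefore jointly continuous on $\mathbb C^+\times[0,1]^{2n}$. Integrate either formula over an interval of the parameter. Both sides of the resulting identity are analytic in $z$, so it holds on all of $\mathbb C^+$. Differentiating it proves the lemma. ∎

For $w\notin\mathbb R$ define
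$$\phi(w)=\frac1\pi\operatorname{Im}\Big(\log(1-w)+w+\frac{w^2}2\Big),$$
and put $\phi(0)=0$. For centered $X$ with variance $\sigma^2$,
$$\frac1\pi\operatorname{Im}\Big(E\log\Big(1-\frac X\omega\Big)+\frac{\sigma^2g^2}2\Big)=E\phi\Big(\frac X\omega\Big)+\frac{\sigma^2}{2\pi}\operatorname{Im}(g^2-\omega^{-2}). \tag{9}$$

**Lemma 5.** *We have $|\phi(w)|\le\kappa(|w|)$. If $|w|\le0.7$, then $|\phi(w)|\le|w|^3/4$.*

*Proof.* For $|w|<1$ we have $\pi|\phi(w)|\le\sum_{k\ge3}|w|^k/k$. For $|w|\le0.7$ this is at most
$$\frac{\log(10/3)-0.945}{0.343}\,|w|^3\le0.76\,|w|^3\le\frac\pi4|w|^3 .$$
For $|w|\le0.8$ it is at most $\frac53|w|^3\le\pi|w|^3$.

For larger $|w|$, assume by symmetry that $\operatorname{Im}w>0$, and write
$$\pi\phi(w)=\arg(1-w)+(1+\operatorname{Re}w)\operatorname{Im}w .$$
If $\operatorname{Re}w\ge-1$, the two terms have opposite signs. For $0.8\le|w|\le1$ this gives $\pi|\phi|\le\max(\frac\pi2,\frac32)\le\pi|w|^3$. For $|w|\ge1$ it gives $\pi|\phi|\le\max(\pi,\frac32|w|^2)\le\pi|w|^2$.

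If $\operatorname{Re}w<-1$, then $\pi|\phi|\le\frac\pi2+\frac12|w|^2\le\pi|w|^2$. ∎

## 3. A bound on the Cauchy transform, and the case $L\ge2/9$

We will use the tangent-line inequality $d^{-2}\ge3-2d$ for $d>0$.

**Lemma 6.** *Let $X$ be centered and finitely supported, let $m\in\mathbb R$, and let $f\ge1/10$. Then*
$$P:=E\frac{(X-m)^2}{(|X-m|+f)^2}\ \ge\ (3-2f)EX^2-3E\kappa(X).$$

*Proof.* Both sides are linear in the law of $X$, which is a mixture of $\delta_0$ and centered two-point laws. The case $\delta_0$ is trivial. After a reflection we may thus assume that $X$ takes the values $-y$ and $x$, with $0<y\le x$.

Put $D=x+y$ and $\alpha=x/D\ge1/2$. The two values have probabilities $\alpha$ and $1-\alpha$, and $\sigma^2=EX^2=xy=\alpha(1-\alpha)D^2$.

We may assume $m\in[-y,x]$, since moving $m$ to the nearest point of this interval decreases $P$. Put $w_1=m+y$, $w_2=x-m$ and $\psi_i=w_i/(w_i+f)$. Then $P=\alpha\psi_1^2+(1-\alpha)\psi_2^2$ and $w_i=f\psi_i+w_i\psi_i$. Hence
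$$D\le f(\psi_1+\psi_2)+D\max_i\psi_i\le f\sqrt{\frac P{\alpha(1-\alpha)}}+D\sqrt{\frac P{1-\alpha}} .$$
Equivalently,
$$P\ge\sigma^2(f+\sqrt\alpha\,D)^{-2}. \tag{10}$$

Suppose $x\le1$. Then $E\kappa(X)=\sigma^2D\,(\alpha^2+(1-\alpha)^2)$. We also have $\sqrt\alpha\le\frac32(\alpha^2+(1-\alpha)^2)$. Indeed, with $\alpha=(1+u)/2$ this reads $8+8u\le9(1+u^2)^2$, which follows from $18u^2-8u+1>0$. So (10) gives
$$P\ge\sigma^2(3-2f-2\sqrt\alpha\,D)\ge(3-2f)\sigma^2-3E\kappa(X).$$

Suppose $x>1$. Then $\sigma^2-E\kappa(X)=\sigma^2y(1-y)_+/D\le\sigma^2/(4D)$. By (10), it suffices to show $(f+D)^{-2}+2f\ge3/(4D)$. Since $D>1$, the left side increases with $f$. It is therefore at least
$$(1.1D)^{-2}+0.2\ge\frac{2\sqrt{0.2}}{1.1D}>\frac3{4D}.\qquad ∎$$

**Lemma 7.** *For every configuration and every $z\in\mathbb C^+$, the following hold.*

*(a) If $L\le3/5$, then $|g|\le(1-\frac32L)^{-1}$.*

*(b) For each $j$, $(1-\sigma_j^2-3L)K_j\le\max(1,|g|^2)$.*

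*Proof.* By (2), $|\omega_j-X_j|\le|X_j-m_j|+1/|g|$.

(a) Put $f=\max(1/|g|,1/10)$. By (2) and Lemma 6, $p_j\ge(3-2f)\sigma_j^2-3E\kappa(X_j)$. Also $|g|^2\ge f^{-2}\ge3-2f$. Now (5) gives $1>3-2f-3L$. So $f>1-\frac32L\ge1/10$, and therefore $f=1/|g|$.

(b) Put $f=\max(1/|g|,1)$. Then $|\omega_i-X_i|\le f(|X_i-m_i|+1)$. Lemma 6 with parameter $1$ gives $p_i\ge f^{-2}(\sigma_i^2-3E\kappa(X_i))$. Using this in (5) for $i\ne j$, we get
$$|g|^2/K_j=1-p_j\ge f^{-2}(1-\sigma_j^2-3L).\qquad ∎$$

**Lemma 8.** *Let $\nu$ have mean zero and variance one, and let $0\le f\le2/3$. If $f>0$, assume that $\nu$ has a density bounded by $1/(\pi f)$. Then $\Delta(\nu)\le\frac59-\frac f2$.*

*Proof.* Fix $x$ and put $t=\nu((x,\infty))$. By reflection it suffices to bound $t+\Phi(x)-1$ from above. We may assume $t>2/9$. Write $t=1/(1+y^2)$ with $0\le y<1.9$.

Let $S$ have law $\nu$. The density bound gives $E(S-x)_+\ge\pi ft^2/2$, and Cauchy–Schwarz gives $E[S;S>x]\le\sqrt{t(1-t)}$. Hence $x\le y-\pi ft/2$.

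Put $x'=y-\pi t/3$. Since $\Phi'\le1/\pi$, we have $\Phi(x)\le\Phi(x')+\frac13-\frac f2$. It remains to show that
$$t+\Phi(x')\le\tfrac{11}9 .$$
We use $\Phi(-1)=\frac13-\frac{\sqrt3}{4\pi}=0.1955\ldots$, which settles the case $x'\le-1$.

If $-1\le x'\le0$, convexity gives $\Phi(x')\le0.5+0.3x'$. Therefore
$$\begin{aligned}(1+y^2)\big(\tfrac{11}9-t-\Phi(x')\big)&\ge\big(\tfrac\pi{10}-\tfrac5{18}\big)-0.3y+\tfrac{13}{18}y^2-0.3y^3\\&\ge0.035625-0.30375y+0.72y^2-0.3y^3\\&=(y-\tfrac14)^2(0.57-0.3y)\ge0 .\end{aligned}$$

If $x'\ge0$, then $y(1+y^2)\ge\pi/3$, so $y>0.7$. The function $\Phi$ is concave on $[0,\infty)$, and its tangent at $1$ gives $\Phi(x')\le0.53+0.28x'$. Thus
$$t+\Phi(x')\le0.53+0.28y+\frac{0.71}{1+y^2}.$$
The right side is convex on $[0.7,1.9]$. At both endpoints it is below $1.22<11/9$. ∎

These lemmas prove $\Delta(\mu)\le L$ when $L\ge2/9$. If $L>3/5$, use Lemma 8 with $f=0$. If $2/9\le L\le3/5$, Lemma 7(a) and Stieltjes inversion allow $f=1-\frac32L$, and then
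$$\Delta(\mu)\le\tfrac1{18}+\tfrac34L\le L .$$

## 4. The main lemma

Conditions (T) and (S) below will be the first-order conditions for thinning and for shrinking a summand.

**Lemma 9.** *Let $X$ be centered and finitely supported, with variance $\sigma^2>0$, and let $\omega\in\mathbb C^+$. Use the notation (1), write $g=a-ib$, and put*
$$\beta=E\kappa(X),\qquad\beta_*=E[|X|^3;|X|\le1]+\tfrac23E[X^2;|X|>1].$$
*Assume that $\beta\le2/9$, $|g|\le3/2$ and $b\le1$, and that $|g|\le1$ if $a\ge0$. Assume also that*
$$E\phi(X/\omega)+\frac{\sigma^2}{2\pi}\operatorname{Im}(g^2-\omega^{-2})\ge\beta, \tag{T}$$
$$\operatorname{Im}(\sigma^2g^2-\zeta)\ge3\pi\beta_*. \tag{S}$$
*Then $(1-\sigma^2)K\ge\max(1,|g|^2)$.*

*Proof.* Note that $b>0$ and $\beta_*\le\beta\le\frac32\beta_*$. By (2), the left side of (S) equals $b(m-2a\sigma^2)$.

For $c\ge0$ we have $|t|^3\ge\frac32ct^2-\frac12c^3$. Taking $c=2/3$ gives $\kappa(t)\ge t^2-\frac4{27}$. Taking $c=\min(\sigma,\frac49)$ gives $\beta_*\ge\frac32c\sigma^2-\frac12c^3\ge c\sigma^2$. Thus
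$$\sigma^2\le\tfrac{10}{27},\qquad\beta_*\ge\sigma^2\min(\sigma,\tfrac49). \tag{11}$$

Suppose that the conclusion fails. This means that
$$p<\sigma^2\ \text{ if }|g|\ge1,\qquad K<\frac1{1-\sigma^2}\ \text{ if }|g|\le1. \tag{12}$$

**Case A: $a<0$.** We contradict (S). Put $h=1/(\omega-m)=g/(1-p)$. We first show that
$$\sigma\le\tfrac13,\qquad|m|\le\tfrac9{32}\sigma,\qquad|h|\le\tfrac{27}{16}. \tag{13}$$

*Proof of (13) when $m\ge0$.* Since $am\le0$, (2) and (3) give
$$p^2+m^2|g|^2\le|\zeta|^2\le\sigma^2Kp .$$
Hence $p\le\sigma^2K$ and $2m|g|\le\sigma^2K$. As $K=|g||h|$, the latter says $m\le\sigma^2|h|/2$.

Next, $|h|\le\frac3{2(1-\sigma^2)}$. For $|g|\ge1$ this is immediate from (12). For $|g|<1$, (12) and $\sigma^2\le10/27$ give
$$|h|^2=\frac K{1-p}\le\frac K{1-\sigma^2K}\le\frac1{1-2\sigma^2}\le\frac9{4(1-\sigma^2)^2}.$$
Now (S), (11), $b\le1$ and $2|a|b\le|g|^2$ imply
$$3\pi\min(\sigma,\tfrac49)\le\frac3{4(1-\sigma^2)}+\frac94 .$$
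By (11) the right side is below $3.45$, so $\sigma<3/8$. The right side is then below $3.13<\pi$, so $\sigma<1/3$. The bounds on $h$ and $m$ in (13) follow.

*Proof of (13) when $m<0$.* Here (S) gives $3\pi\min(\sigma,\frac49)\le\frac94$, so $\sigma<1/4$. It also gives
$$|m|\le2|a|\sigma^2-3\pi\beta_*/b\le3\sigma^2(1-\pi\sigma)\le\frac{3\sigma}{4\pi}<\frac\sigma4 .$$
If $|g|\ge1$, then $p<1/16$, so $|h|\le1.6$. If $|g|<1$, then (2), (3) and (12) give
$$p\le|m|+\sigma\sqrt K\le\tfrac1{16}+\tfrac1{\sqrt{15}}<\tfrac13,$$
so $|h|\le1.5$. This proves (13).

Now define
$$J(w)=-\operatorname{Im}\frac{w^3}{1-w}=\big(1+2\operatorname{Re}w-|1-w|^{-2}\big)\operatorname{Im}w .$$
We claim that, for $w=0$ and for $w$ in the open first or third quadrant,
$$J(w)\le\min(|w|^3,\sqrt2\,|w|^2). \tag{14}$$
In the third quadrant this follows from $|1-w|\ge\max(1,|w|)$. In the first quadrant write $w=u+iv$. From $|1-w|^{-2}\ge2-|1-w|^2$ we get $J(w)\le v|w|^2$. This gives the first bound, and also the second if $v\le\sqrt2$. If $v>\sqrt2$, then
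$$J(w)\le v+2uv\le\frac{v^2}{\sqrt2}+\Big(\sqrt2u^2+\frac{v^2}{\sqrt2}\Big)=\sqrt2|w|^2 .$$

Put $W=X-m$. The definition of $m$ says that $E[W|1-hW|^{-2}]=0$. Since $a<0$,
$$(1-p)EJ(hW)=b\Big(m-\frac{2a(\sigma^2+m^2)}{1-p}\Big)\ge b(m-2a\sigma^2)\ge3\pi\beta_* .$$
The point $h$ lies in the third quadrant, and $(1-p)|h|^2=|g||h|\le81/32$. Put $A=\frac{81}{32}\cdot\frac{27}{16}$ and $\varepsilon=\frac9{32}$. Then (14) gives
$$3\pi\beta_*\le E\min\big(A|W|^3,\ \tfrac{81}{32}\sqrt2\,W^2\big).$$
On $\{|X|\le1\}$, convexity gives
$$|W|^3\le(|X|+\varepsilon\sigma)^3\le(1+\varepsilon)^2(|X|^3+\varepsilon\sigma^3).$$
On $\{|X|>1\}$ we have $|W|\le\frac{35}{32}|X|$, so
$$\tfrac{81}{32}\sqrt2\,W^2\le4.3X^2\le A(1+\varepsilon)^2\cdot\tfrac23X^2 .$$
By (11) and (13), $\sigma^3\le\beta_*$. We obtain
$$3\pi\beta_*\le A(1+\varepsilon)^2(\beta_*+\varepsilon\sigma^3)\le A(1+\varepsilon)^3\beta_*<9\beta_*,$$
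a contradiction.

**Case B: $a\ge0$.** Now $|g|\le1$, and we contradict (T). Put
$$k=\zeta/\sigma^2,\qquad\ell=\beta_*/\sigma^2,\qquad\rho=1/|\omega| .$$
From (S), (3) and (12),
$$|\operatorname{Im}k|\ge3\pi\ell,\qquad|g|^2+\sigma^2|k|^2\le K<\frac1{1-\sigma^2}. \tag{15}$$
With (11), this gives $3\pi\sigma\min(\sigma,\frac49)\le\sigma|k|\le\sqrt{27/17}<3\pi/7$. Hence $\sigma^2<1/7$. It follows that $\sigma\le\ell$ and $K<1+\frac76\sigma^2<\frac76$.

Since $|g|=\rho|1+\sigma^2k|$, (15) implies
$$\rho^2(1+2\sigma^2\operatorname{Re}k)+\sigma^2|k|^2<1+\tfrac76\sigma^2. \tag{16}$$
Since $|g-\omega^{-1}|=\rho\sigma^2|k|$, (T) implies
$$\beta\le E\phi(X/\omega)+e,\qquad e:=\frac{\sigma^4|k|\,\rho(\rho+|g|)}{2\pi}. \tag{17}$$

Put $\beta_0=E[|X|^3;|X|\le2/3]$. By Lemma 5,
$$E\phi(X/\omega)\le\max(1,\rho)^3\big(\beta-\tfrac34\beta_0\big)\qquad\text{if }\rho\le1.05. \tag{18}$$
Also $E[X^2;|X|>2/3]\le\frac32\beta_*$. So Jensen's inequality gives
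$$\tfrac34\beta_0\ge\tfrac34\big(1-\tfrac32\ell\big)^{3/2}\sigma^3>0.3\,\sigma^3\qquad\text{if }\ell\le0.3. \tag{19}$$
There are three subcases.

*(i) $\rho\le1$ and $\ell\le0.3$.* By (15), $\sigma|k|\le\sqrt K$ and $\sigma|k||g|\le K/2$. Then (17) and (18) give
$$\tfrac34\beta_0\le e\le\frac{\sqrt K+K/2}{2\pi}\,\sigma^3<0.27\,\sigma^3 .$$
This contradicts (19).

*(ii) $\rho\le1$ and $\ell>0.3$.* Here $|\operatorname{Im}k|>2.8$. By (16) and $2|\operatorname{Re}k|\le2+\frac12(\operatorname{Re}k)^2$,
$$\frac{1-\rho^2}{\sigma^2}\ge\frac{|k|^2}2+\frac{(\operatorname{Im}k)^2}2-\frac{19}6\ge\frac{|k|^2}2\ge1.4|k| .$$
As $\beta\ge\beta_*>0.3\sigma^2$, we get
$$(1-\rho^2)\beta\ge0.42\,\sigma^4|k|>\sigma^4|k|/\pi\ge e .$$
Lemma 5 gives $E\phi(X/\omega)\le\rho^2\beta$, so this contradicts (17).

*(iii) $\rho>1$.* Now $|g|^2\ge1+2\sigma^2\operatorname{Re}k$, so (15) gives $|k+1|^2<13/6<9/4$. Thus $|k|<5/2$ and $|\operatorname{Im}k|<3/2$. Therefore $\sigma\le\ell<1/6$ and $\beta\le\sigma^2/4$.

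By (3) and (15), $|\omega|^2>1-2\sigma^2$. Hence $\rho<1.05$ and $1-\rho^{-3}\le3\sigma^2$. Then (17) and (18) give
$$\tfrac34\beta_0\le(1-\rho^{-3})\beta+\rho^{-3}e\le\Big(\frac34+\frac5{2\pi}\Big)\sigma^4<0.26\,\sigma^3 .$$
This contradicts (19). ∎

## 5. Proof of Theorem 1

### The inequality

By Section 3 we may assume $L\le2/9$. By (7) and reflection, it suffices to prove $T_\mu-T_\gamma\le L$ on $\mathbb C^+$.

Suppose that this fails at a point with imaginary part $\eta>0$. On $\mathbb R\times[0,1]^{2n}$ consider
$$\Psi(x,s,\lambda)=(T_{\nu^{s,\lambda}}-T_\gamma)(x+i\eta)-\sum_js_jE\kappa(\lambda_jX_j).$$
This function is continuous and takes a positive value. Its first term tends to zero as $|x|\to\infty$, uniformly in $(s,\lambda)$. So $\Psi$ attains a positive maximum at some point $(x,s,\lambda)$.

Put $z=x+i\eta$. For the rest of this argument, $g=a-ib$, $\tau$, $\omega_j$, $\sigma_j$, $p_j$ and $\zeta_j$ refer to the maximizing configuration $(\nu_j)$ at $z$. Call $j$ *active* if $\nu_j\ne\delta_0$. At least one index is active, because the maximum is positive. For inactive $j$ we have $\sigma_j=p_j=\zeta_j=0$.

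We check the hypotheses of Lemma 9 for $(\nu_j,\omega_j)$, for each active $j$.

- The deformation does not increase $L$. Hence $\int\kappa\,d\nu_j\le2/9$, and $|g|\le3/2$ by Lemma 7(a).

- We have $s_j>0$, so the left derivative of $\Psi$ in $s_j$ is nonnegative. Multiply it by $s_j$. By Lemma 4 and (9), the resulting inequality is (T).

- We have $\lambda_j>0$, so the left derivative of $\Psi$ in $\lambda_j$ is nonnegative. The left derivative of $u\mapsto\kappa(ut)$ at $u=1$ is $3|t|^3$ for $|t|\le1$, and $2t^2$ for $|t|>1$. Multiplying by $\lambda_j$ and using Lemma 4 gives (S).

- Write $g_0=G_\gamma(z)$ and $a_0=\operatorname{Re}g_0$. The condition $\partial_x\Psi=0$ says that $\operatorname{Im}g=\operatorname{Im}g_0$. In particular, $b<1$.

- Sum (S) over the active indices and use (6). This gives
$$0<\operatorname{Im}(g^2-zg+1)=\operatorname{Im}\big[(g-g_0)(g+g_0-z)\big]=(a_0-a)(2b+\eta).$$
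So $a<a_0$. If $a\ge0$, it follows that $|g|<|g_0|<1$.

Thus Lemma 9 applies to every active $j$. Put $d=\min(1,|g|^2)$. The conclusion of the lemma reads $1-p_j\le d(1-\sigma_j^2)$, that is,
$$p_j\ge(1-d)+d\sigma_j^2 .$$
Summing over the nonempty set of active indices gives
$$\tau|g|^2+\sum_jp_j\ge d\tau+(1-d)+d(1-\tau)=1 .$$
This contradicts (5). Hence $\Delta(\mu)\le L$. Finally, $L\le L_{2+\delta}$ because $\kappa(t)\le|t|^{2+\delta}$.

### Optimality

Fix $\theta>1$ and $u\in(1,\theta)$. For small $\epsilon>0$, let $\nu$ be the free convolution of $\gamma_{1-\epsilon\theta^2}$ with the centered free Poisson law of rate $\epsilon$ and jump size $\theta$. Its first two free cumulants are $0$ and $1$, and its $k$-th free cumulant is $\epsilon\theta^k$ for $k\ge3$.

For large $|w|$ we therefore have $G_\nu(H(w))=1/w$, where
$$H(w)=w+\frac{1-\epsilon\theta^2}w+\frac{\epsilon\theta^2}{w-\theta}.$$
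Take $\epsilon$ so small that $H(u)>2$ and $H'(u)>0$. For $w=u+iv$ with $v>0$,
$$\operatorname{Im}H(w)=v\Big(1-\frac{1-\epsilon\theta^2}{|w|^2}-\frac{\epsilon\theta^2}{|w-\theta|^2}\Big)\ge vH'(u)>0 .$$
By analytic continuation, $G_\nu(H(w))=1/w$ on this whole ray. Integrating $H'(w)/w$ and comparing at infinity gives
$$U_\nu(H(w))=(1-\epsilon)\log w+\epsilon\log(w-\theta)+\frac{1-\epsilon\theta^2}{2w^2}+\frac{\epsilon\theta}{w-\theta}.$$
As $v\downarrow0$, we get $T_\nu(H(w))\to\epsilon$. At the same time $H(w)\to H(u)>2$, so $\arg(H(w)-t)\to0$ for every $t\le2$. It follows that $\nu((2,\infty))\ge\epsilon$, and hence $\Delta(\nu)\ge\epsilon$.

Now let $B$ be a Bernoulli variable with mean $\epsilon/n$, and let $R$ be a classically independent uniform random sign. Put
$$Y_n=\theta\Big(B-\frac\epsilon n\Big)+\frac{c_nR}{\sqrt n},\qquad c_n^2=1-\epsilon\theta^2\Big(1-\frac\epsilon n\Big).$$
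Then $EY_n=0$ and $nEY_n^2=1$. Moreover, $nEY_n^k\to\epsilon\theta^k$ for integers $k\ge3$, and $nE|Y_n|^{2+\delta}\to\epsilon\theta^{2+\delta}$.

Let $\mu^{(n)}$ be the $n$-fold free convolution of the law of $Y_n$. By the moment–cumulant formula, its $k$-th free cumulant is $nEY_n^k+O(1/n)$. So $\mu^{(n)}\to\nu$ weakly, and
$$L_{2+\delta}\to\epsilon\theta^{2+\delta},\qquad\liminf_{n\to\infty}\frac{\Delta(\mu^{(n)})}{L_{2+\delta}}\ge\theta^{-2-\delta}.$$
We may take $\theta$ arbitrarily close to $1$, and then $\epsilon$ arbitrarily small. This completes the proof of Theorem 1. ∎

## 6. Proofs of Theorem 2 and Corollary 3

In the two bounds below, all implied constants are absolute. Put $q_j=E\min(X_j^2,X_j^4)$ and $M_j=E[X_j^3;|X_j|\le1]$. By Cauchy–Schwarz,
$$|M_j|\le\sigma_j^2\le\sqrt{q_j}+q_j\le2\sqrt{q_j},\qquad|M|\le L\le\sqrt Q. \tag{20}$$

### The upper bound

Since $\Delta\le1$, we may assume $Q\le1/100$. Then $L\le1/10$ and $\sigma_j^2\le1/5$.

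Use the deformation with all $\lambda_j=1$ and all $s_j=s\in[0,1]$. Its law $\nu^s$ runs from $\gamma$ to $\mu$. Fix $z\in\mathbb C^+$, and let $g,\omega_j,K_j$ belong to the deformed configuration. Lemma 7 and (3) give
$$|g|\le\frac1{1-\frac32L}<1.2,\qquad K_j<3,\qquad|\omega_j|^2\ge\frac13-\frac15>\frac19 .$$

Let $Y$ have law $(1-s)\delta_0+s\mu_j$, and put $r=(\omega_j-Y)^{-1}$. Then $\omega_jg-1=E[Y(r-\omega_j^{-1})]$. Using $r-\omega_j^{-1}=Yr/\omega_j$ when $|Y|\le1$, and the triangle inequality otherwise, we get
$$|Y(r-\omega_j^{-1})|\le3\min(|Y|,Y^2)\,(|r|+1).$$
Cauchy–Schwarz now gives
$$|g-\omega_j^{-1}|=O(\sqrt{q_j}). \tag{21}$$

By the power series of $\phi$ and Lemma 5, $\phi(w)=-\frac1{3\pi}\operatorname{Im}w^3+O(|w|^4)$ for all $w$. Use this on $\{|X_j|\le1\}$, and use $|\phi(w)|\le|w|^2$ on the complement. We obtain
$$E\phi(X_j/\omega_j)=-\frac{M_j}{3\pi}\operatorname{Im}\omega_j^{-3}+O(q_j).$$
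By (20) and (21), both $M_j(g^3-\omega_j^{-3})$ and $\sigma_j^2(g^2-\omega_j^{-2})$ are $O(q_j)$. Lemma 4 and (9) therefore give, uniformly in $z\in\mathbb C^+$,
$$T_\mu(z)-T_\gamma(z)=-\frac M{3\pi}\int_0^1\operatorname{Im}\big(G_{\nu^s}(z)^3\big)\,ds+O(Q). \tag{22}$$
We have $|g|^3\le1+O(L)$ and $|M|L\le Q$. So (7) and (22) prove the upper bound. The fourth-moment form follows from $Q\le L_4$ and $|M-\sum_jEX_j^3|\le L_4$.

### The lower bound

Take the original configuration and $z=3i/2$, so that $g_0=G_\gamma(z)=-i/2$. Write $\Delta=\Delta(\mu)$. Integration by parts gives $g-g_0=O(\Delta)$. Jensen's inequality gives $|g|\ge-\operatorname{Im}g\ge6/13$.

Since $\operatorname{Im}\omega_j\ge3/2$,
$$\zeta_j=E\frac{X_j^2}{\omega_j(\omega_j-X_j)}=O(\sigma_j^2),\qquad\omega_j=\frac{1+\zeta_j}g=2i+O(\sigma_j^2+\Delta).$$
For real $t$, the map $\omega\mapsto1/(\omega(\omega-t))$ is $1$-Lipschitz on $\{\operatorname{Im}\omega\ge3/2\}$. Replacing $\omega_j$ by $2i$ and $g$ by $g_0$ thus gives
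$$\sigma_j^2g^2-\zeta_j=\frac14E\frac{X_j^3}{2i-X_j}+O(\sigma_j^4+\sigma_j^2\Delta).$$
By (6), the sum of the left sides is $g^2-zg+1=O(\Delta)$. Taking real and imaginary parts, we find
$$\sum_jE\frac{X_j^4}{4+X_j^2}+\Big|\sum_jE\frac{4X_j^3}{4+X_j^2}\Big|=O\Big(\Delta+\sum_j\sigma_j^4\Big).$$
The first sum is at least $Q/5$. The second sum differs from $M$ by at most $Q$, because
$$\Big|\frac{4t^3}{4+t^2}-t^3\mathbf 1_{|t|\le1}\Big|\le\min(t^2,t^4).$$
This proves the lower bound.

### Optimality of $1/(3\pi)$

Let each $X_j$ have the law of $\xi/\sqrt n$, where $\xi$ is finitely supported, centered, of variance one, and $E\xi^3\ne0$. For large $n$ we have $M=E\xi^3/\sqrt n$ and $Q=E\xi^4/n$.

Fix $\eta>0$. By Theorem 1 for configurations, $G_{\nu^s}(i\eta)\to G_\gamma(i\eta)$ uniformly in $s$. The limit is purely imaginary. So (7) and (22) give
$$\liminf_{n\to\infty}\frac{\Delta(\mu)}{|M|}\ge\frac{|G_\gamma(i\eta)|^3}{3\pi}.$$
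As $\eta\downarrow0$, the right side tends to $1/(3\pi)$. Since $Q/|M|\to0$, the coefficient cannot be lowered. ∎

### Proof of Corollary 3

The law of $\theta$ is invariant under sign changes of the coordinates. Also $E_\theta\theta_j^4\le3/n^2$ and $E_\theta\theta_j^6\le15/n^3$. Since $(E\xi_j^3)^2\le m_4$,
$$E_\theta\Big(\sum_j\theta_j^3E\xi_j^3\Big)^2\le\frac{15m_4}{n^2},\qquad E_\theta\sum_j\theta_j^4E\xi_j^4\le\frac{3m_4}n .$$
Apply the fourth-moment form of Theorem 2 and use $m_4\ge1$. ∎
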